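\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{hypothesis}{Hypothesis}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ai}{Ai}
\newcommand{\n}[1]{\|#1\|}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}

\title{Navier--Stokes eigenvalues and no-slip walls in the inviscid limit}
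\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For any smooth steady flow in a bounded domain with no-slip walls at rest, we prove that the eigenvalues of the linearized Navier--Stokes equation beyond the short-wave exponent converge, with multiplicities, to those of the linearized Euler equation. In two dimensions the convergence holds in the whole unstable half-plane. In three dimensions the threshold is sharp: when it is reached only on a generic analytic family of invariant tori, at least $\nu^{-1+o(1)}$ eigenvalues gather there as the viscosity $\nu$ goes to $0$, and the viscous growth rate converges to that of the Euler group.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $d\in\{2,3\}$ and $X=\R^d/\Gamma$, where $\Gamma$ is a discrete, possibly trivial, group of translations. Let $\Omega\subseteq X$ be a bounded connected open set with smooth boundary, for instance a container, a periodic channel or a periodic pipe. Let $u$ be a real $C^\infty$ divergence-free vector field on $\overline\Omega$, tangent to $\partial\Omega$, and let $A=(\partial_ju_i)_{i,j}$ be its Jacobian matrix. With a suitable force, $u$ is a steady solution of the Navier--Stokes equation with viscosity $\nu>0$. Its small perturbations obey
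\begin{equation}\label{eq:NS}
\partial_tv+u\cdot\nabla v+Av+\nabla p=\nu\Delta v,\qquad \dv v=0,\qquad v_{|\partial\Omega}=0.
\end{equation}
At $\nu=0$ this is the linearized Euler equation, for which only the normal component of $v$ vanishes on $\partial\Omega$. Much of the theory of hydrodynamic stability rests on the expectation that the fast instabilities of \eqref{eq:NS}, those whose growth rate stays positive as $\nu\to0$, are exactly the instabilities of the inviscid equation.

For a plane shear flow, \eqref{eq:NS} reduces to the Orr--Sommerfeld equation. J\'ez\'equel and Wang \cite{JW} describe the inviscid limit of its eigenvalues, and point to the boundary conditions as an obstacle to treating profiles that depend on several variables. Our main results (Theorems \ref{th:limit} and \ref{th:plane}) establish the inviscid limit of unstable eigenvalues for flows and domains with no symmetry or analyticity. They say that a no-slip wall at rest can neither create nor destroy a fast instability, beyond a threshold $\mu$ set by short waves in the interior. In the plane, the threshold can be lowered to $0$.

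Boundary layer expansions are not enough for this purpose, since they fail at tangential frequencies of order $\nu^{-1/2}$. Instead, we cut a quasimode into small pieces and follow each piece along the flow for a long but fixed time. In the moving frame the transport term disappears and the coefficients can be frozen, at all frequencies at once. A piece at the wall then sees Couette flow in a half-space, where growth is subexponential uniformly in $\nu$.

In three dimensions, the inviscid growth rate may be $\mu$ itself, and need not come from an eigenvalue. One may then ask whether the viscous operator has eigenvalues that grow at this rate, or only transient growth. Theorem \ref{th:tori} produces such eigenvalues for flows with invariant tori. Its proof uses a trace formula at times of order $\log(1/\nu)$, which is made possible by the uniform bounds of Theorem \ref{th:limit}.

\subsection{Main results}

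Let $\cV$ be the space of complex divergence-free vector fields in $C_c^\infty(\Omega)$. Let $H$ and $V$ be its closures in $L^2$ and $H^1$, and let $P$ be the orthogonal projector from $L^2$ onto $H$. For $\nu>0$, the generator of \eqref{eq:NS} on $H$ is
\[
L_\nu v=P(\nu\Delta v-u\cdot\nabla v-Av),\qquad D(L_\nu)=H^2(\Omega)\cap V .
\]
It has compact resolvent, and we write $s(L_\nu)$ for the supremum of the real parts of its eigenvalues. Let $L_0$ be the closure of the operator given on $\cV$ by the same formula with $\nu=0$. It generates a group, with growth rate
\[
\omega_0=\lim_{t\to+\infty}t^{-1}\log\n{e^{tL_0}}.
\]
Multiplicities are always algebraic.

Let $\Phi_t$ be the flow of $u$. For $x\in\overline\Omega$ and $\xi\in\R^d\setminus\{0\}$, put $\xi_t=d\Phi_t(x)^{-\top}\xi$. The amplitude of a short wave with wave vector $\xi_t$ solves
\begin{equation}\label{eq:amplitude}
\dot a=\Big(2\frac{\xi_t\xi_t^\top}{|\xi_t|^2}-1\Big)A(\Phi_tx)\,a .
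\end{equation}
This equation conserves $\xi_t\cdot a$. We denote its solution operator by $B_t(x,\xi):\xi^\perp\to\xi_t^\perp$. For a non-empty closed invariant set $F\subseteq\overline\Omega$, define
\[
\mu(F)=\lim_{t\to+\infty}\frac1t\log\sup_{x\in F,\ \xi\neq0}\n{B_t(x,\xi)},\qquad \mu=\mu(\overline\Omega).
\]
These numbers are non-negative (see \S\ref{ss:general}). On a torus, $e^{t\mu}$ is the essential spectral radius of $e^{tL_0}$ \cite{Vi}.

\begin{hypothesis}\label{hyp:wall}
For every $x\in\partial\Omega$, the matrix $A(x)$ vanishes on $T_x\partial\Omega$, and $A(\Phi_tx)=A(x)$ for all $t$.
\end{hypothesis}

\emph{Every flow that vanishes on $\partial\Omega$ satisfies Hypothesis \ref{hyp:wall}.} So do unidirectional flows between sliding plates.

\begin{definition}
Let $\Sigma$ be a set of complex numbers with multiplicities. We say that the spectrum of $L_\nu$ \emph{converges to $\Sigma$ in $\{\re z>\gamma_0\}$} if the following holds whenever $\gamma>\gamma_0$ is not the real part of a point of $\Sigma$. Counted with multiplicities, $\Sigma$ has finitely many points $\lambda_1,\dots,\lambda_m$ in $\{\re z>\gamma\}$; for small $\nu$, the operator $L_\nu$ has exactly $m$ eigenvalues there; and these can be numbered so that $\lambda_j(\nu)\to\lambda_j$ as $\nu\to0$.
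\end{definition}

\begin{theorem}\label{th:limit}
Assume Hypothesis \ref{hyp:wall}.
\begin{enumerate}[label=(\roman*)]
\item In $\{\re z>\mu\}$, the spectrum of $L_0$ consists of isolated eigenvalues of finite multiplicity, and the spectrum of $L_\nu$ converges to it.
\item The growth rate $\omega_0$ is the largest among $\mu$ and the real parts of these eigenvalues. For every $\gamma>\omega_0$ there are $C,\nu_0>0$ such that
\[
\n{e^{tL_\nu}}_{H\to H}\leq Ce^{\gamma t}\qquad\text{for all } t\geq0 \text{ and }\nu\in[0,\nu_0].
\]
\end{enumerate}
\end{theorem}

In the plane, $\mu$ is positive as soon as $u$ has a hyperbolic stagnation point. The viscous eigenvalues ignore this growth.

\begin{theorem}\label{th:plane}
Assume Hypothesis \ref{hyp:wall} and $d=2$. In $\{\re z>0\}$, the spectrum of $L_\nu$ converges to the set of eigenvalues of $L_0$ acting on $H\cap H^1(\Omega)$.
\end{theorem}

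In particular, a plane flow that vanishes on the walls has a fast viscous instability if and only if it has an unstable inviscid mode of finite enstrophy. The situation in three dimensions is different. We study it for flows with invariant tori, the typical structure of analytic steady Euler flows with non-constant Bernoulli function \cite{Ar}. Write $\T=\R/\Z$.

\begin{hypothesis}\label{hyp:tori}
We have $d=3$, and there is an open set $\cW\subseteq\Omega$ with analytic coordinates $(I,\theta)\in J\times\T^2$, where $J$ is an open interval, such that:
\begin{enumerate}[label=(\alph*)]
\item $u=\varpi(I)\cdot\partial_\theta$ on $\cW$, where $\varpi:J\to\R^2$ is analytic and $\det(\varpi,\varpi')\neq0$ on $J$;
\item $\mu(\overline\Omega\setminus\cW)<\mu$;
\item for every compact $J'\subset J$ and every $\epsilon>0$ there is $c>0$ such that $|t-t'|\geq ce^{-\epsilon t}$ whenever $t$ and $t'$ are periods of two different tori $I,I'\in J'$.
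\end{enumerate}
Here, a period of the torus $I$ is any $t>0$ such that $t\varpi(I)\in\Z^2$. A torus that has a period is called rational.
\end{hypothesis}

\begin{theorem}\label{th:tori}
Assume Hypotheses \ref{hyp:wall} and \ref{hyp:tori}. Let $\gamma<\mu$ and $\delta>0$. For all sufficiently small $\nu>0$, the operator $L_\nu$ has at least $\nu^{-1+\delta}$ eigenvalues in $\{\re z>\gamma\}$. Consequently,
\[
\lim_{\nu\to0}s(L_\nu)=\omega_0 .
\]
\end{theorem}

\begin{remark}
Theorem \ref{th:tori} shows that the half-plane in Theorem \ref{th:limit} cannot be enlarged when $d=3$. It requires no symmetry, and the flow may be chaotic outside $\cW$. If the tori fill $\Omega$, then (b) only says that $\mu>0$. Condition (c) is a weak non-resonance condition, which holds for almost every member of a one-parameter family of time changes. See \S\ref{s:examples} for these facts and for examples.
\end{remark}

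\begin{remark}
Three questions are left open. First, we do not know whether (c) can be removed. Second, if $u$ is only assumed tangent to $\partial\Omega$, our proof gives Theorem \ref{th:limit}(i) with $\mu$ replaced by $\max(\mu,\max_{\partial\Omega}|A|)$, using the energy inequality in place of Lemma \ref{lem:couette}. We do not know whether this loss is real. Third, we do not continue the spectrum across the imaginary axis, as \cite{JW} does for shear flows.
\end{remark}

\subsection{Context}

For shear flows, the comparison of viscous and inviscid eigenvalues goes back to Heisenberg, Lin and Wasow, see \cite{Lin}. Li and Lin \cite{LL} use the persistence of unstable Rayleigh modes between no-slip walls. In \cite{JW}, complex deformation carries the comparison through the continuous spectrum, and the boundary conditions are treated by the Vishik--Lyusternik method in one variable. A wall can destabilize a flow that is stable without viscosity, as proved by Grenier, Guo and Nguyen \cite{GGN}, but the growth rates found there tend to $0$ with $\nu$. Theorem \ref{th:limit} shows that this slowness is a general fact.

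For general flows, the system \eqref{eq:amplitude} was used as an instability criterion by Friedlander and Vishik \cite{FV} and by Lifschitz and Hameiri \cite{LH}. Vishik and Friedlander \cite{VF} showed, in the absence of walls, that a fast viscous instability requires an inviscid one. The work closest to ours is that of Shvydkoy and Friedlander \cite{SF}. They prove the spectral convergence of Theorem \ref{th:limit} when $\Omega$ is a torus, and observe that in two dimensions it extends to the whole unstable half-plane. Their proof writes $e^{tL_\nu}$ as a transported pseudodifferential operator, a description that breaks down at a no-slip wall. We know of no earlier version of Theorems \ref{th:limit} and \ref{th:plane} for general flows with such walls. Our treatment of the wall relies on Romanov's analysis of Couette flow \cite{Ro}, in the form given by Chen, Li, Wei and Zhang \cite{CLWZ,CWZ}. The passage from estimates on weakly null sequences to the stability of eigenvalues follows Vock and Hunziker \cite{VH}.

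The results of \cite{SF} say nothing about eigenvalues with real part at most $\mu$. For columnar vortices, where variables separate, Leibovich and Stewartson \cite{LS} found inviscid modes with short-wave growth rates by formal asymptotics, and Albritton and O\.za\'nski \cite{AO} constructed them rigorously. We are not aware of a result like Theorem \ref{th:tori} for flows without symmetry. The idea of detecting the spectrum of a non-self-adjoint problem through the contribution of a closed orbit to a trace comes from scattering theory, see Sj\"ostrand and Zworski \cite{SZ}. The contribution of a rational torus resembles the one found by Berry and Tabor \cite{BT}.

\subsection{Structure of the paper}

Section \ref{s:linear} contains general facts and the study of linear flows. In \S\ref{s:estimate} we prove a Fredholm estimate that is uniform in $\nu$. Theorems \ref{th:limit} and \ref{th:plane} are deduced from it in \S\ref{s:limit}. The trace formula and Theorem \ref{th:tori} are proved in \S\ref{s:tori}, and \S\ref{s:examples} contains examples.

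\section{Transport and linear flows}\label{s:linear}

We collect some functional analytic facts in \S\ref{ss:general}. The model problems obtained by freezing coefficients are studied in \S\ref{ss:models}.

\subsection{Generalities}\label{ss:general}

We write $\n\cdot$ for $L^2$ norms and operator norms, $\n\cdot_1$ for the trace norm, and $\Lambda=\max|A|$. We always take $\nu\leq1$.

The pressure term in \eqref{eq:amplitude} is orthogonal to $a\in\xi_t^\perp$, so $\n{B_t}\leq e^{\Lambda t}$. For solutions $a,\tilde a\in\xi_t^\perp$, differentiation and $\tr A=0$ show that
\begin{equation}\label{eq:det}
\det(a,\xi_t)\ \text{ (if $d=2$)},\qquad \det(a,\tilde a,\xi_t)\ \text{ (if $d=3$)}\qquad\text{do not depend on $t$.}
\end{equation}
Since $\det d\Phi_t=1$, for all $x$ and $t$ there is $\xi\neq0$ with $|\xi_t|\leq|\xi|$. For this $\xi$ we get $\n{B_t(x,\xi)}\geq1$. Hence $\mu(F)\geq0$.

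It will be useful to add an absorbing term. For a non-negative $b\in C_c^\infty(\Omega)$, let $L^b_\nu=L_\nu-Pb$. Integration by parts gives
\begin{equation}\label{eq:energy}
\re\langle L_\nu^bv,v\rangle\leq-\nu\n{\nabla v}^2+\Lambda\n v^2 .
\end{equation}

The pull-back of a vector field by a diffeomorphism $\Psi$ is $\Psi^*v=(d\Psi)^{-1}v\circ\Psi$. If $\Psi$ preserves volume, then $\dv\Psi^*v=(\dv v)\circ\Psi$. Thus $\Phi_t^*$ is a strongly continuous group on $H$ and on $V$, which preserves $\cV$. Its generator on $H$ is the Lie derivative $\cL=u\cdot\nabla-A$, for which $\cV$ is a core, and
\[
L_\nu^b=\nu P\Delta-\cL-P(2A+b).
\]
In particular, $L_0^b$ generates a group. The operator $\cL+PA$ generates a group and is skew-symmetric on $\cV$, so it is skew-adjoint. Therefore $\cV$ is also a core for $(L_0^b)^*$. Testing against $\cV$, we find that
\begin{equation}\label{eq:closed}
\nu_n\to0,\quad v_n\rightharpoonup v,\quad L^b_{\nu_n}v_n\rightharpoonup g\qquad\Longrightarrow\qquad v\in D(L_0),\quad L_0^bv=g .
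\end{equation}

We use the Gearhart--Pr\"uss theorem in the following quantitative form \cite{HS}. Suppose that a semigroup on a Hilbert space satisfies $\n{e^{tL}}\leq e^{\Lambda t}$, and that $(z-L)^{-1}$ exists and is bounded by $C_0$ for $\re z\geq\gamma$. Then $\n{e^{tL}}\leq Ce^{\gamma t}$, where $C$ depends only on $\Lambda$, $\gamma$ and $C_0$.

\subsection{Model problems}\label{ss:models}

Fix $x\in\overline\Omega$ and put $A(t)=A(\Phi_tx)$. The flow of the linear field $y\mapsto A(t)y$ is $M_t=d\Phi_t(x)$. Let $E=\R^d$ if $x\in\Omega$, and let $E$ be the tangent half-space if $x\in\partial\Omega$. In the second case, Hypothesis \ref{hyp:wall} and $\tr A=0$ give orthonormal coordinates in which
\begin{equation}\label{eq:couette}
E=\{y_2>0\},\qquad A(t)y=\alpha y_2e_1,\qquad|\alpha|\leq\Lambda .
\end{equation}
In both cases $M_tE=E$. Consider on $E$ the problem
\begin{equation}\label{eq:model}
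\begin{gathered}
\partial_tw+(A(t)y)\cdot\nabla w+A(t)w+b(\Phi_tx)w+\nabla\pi-\nu\Delta w=r+\sqrt\nu\,\dv r',\\
\dv w=0,\qquad w_{|\partial E}=0.
\end{gathered}
\end{equation}
Pulling back by $M_t$ removes the unbounded coefficient and leaves a Stokes system whose coefficients depend only on $t$. So \eqref{eq:model} is well posed in the energy class. Let $g_T(x)$ be the supremum over $\nu>0$ of the $L^2$ norm of its solution operator at time $T$, for $b,r,r'=0$. The energy inequality gives
\begin{equation}\label{eq:duhamel}
\n{w(T)}\leq g_T(x)e^{-\int_0^Tb(\Phi_tx)\,dt}\n{w(0)}+C_T\n{(r,r')}_{L^2((0,T)\times E)} .
\end{equation}
If $E=\R^d$ and $b,r,r'=0$, the Fourier transform of the solution is
\[
\hat w(t,\xi_t)=e^{-\nu\int_0^t|\xi_s|^2ds}B_t(x,\xi)\hat w(0,\xi).
\]
Hence
\begin{equation}\label{eq:kelvin}
g_T(x)\leq\sup_{\xi\neq0}\n{B_T(x,\xi)}\qquad\text{for }x\in\Omega .
\end{equation}
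At the wall we have the following bound.

\begin{lemma}\label{lem:couette}
For every $\epsilon>0$ there is $C$ such that $g_t(x)\leq Ce^{\epsilon t}$ for all $x\in\partial\Omega$ and $t\geq0$.
\end{lemma}

The proof uses a known property of the function
\[
A_0(\zeta)=\int_{e^{i\pi/6}\zeta}^{\infty}\Ai(s)\,ds .
\]
It has no zero in $\{\im\zeta\leq0\}$, and there is $c>0$ such that
\begin{equation}\label{eq:airy}
\re\frac{A_0'(\zeta)}{A_0(\zeta)}\leq-c\,(1+|\zeta|^{1/2})\qquad\text{for }\im\zeta\leq0 .
\end{equation}
See \cite{Ro}, \cite{CLWZ} and \cite[Lemma 5.1]{CWZ}.

\begin{proof}[Proof of Lemma \ref{lem:couette}]
In the coordinates \eqref{eq:couette}, take the Fourier transform in the tangential variables, with dual variable $k\neq0$. The components of $w$ along $k$ and $e_2$ solve a closed two-dimensional problem with shear rate $\sigma=\alpha k_1/|k|$. When $d=3$, the remaining component satisfies $\frac d{dt}\n{w_\perp}\leq|\alpha|\n{w_2}$. So it is enough to treat the two-dimensional problem. If $\sigma=0$, it is dissipative. Otherwise, rescale $y_2$ by $|k|$ and time by $|\sigma|\leq\Lambda$, and replace $(w_1,w_2)$ by $(-\bar w_1,\bar w_2)$ if $\sigma<0$. We are left with the problem
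\[
\partial_tw+iyw+w_2e_1+(i\pi,\pi')=\eta(w''-w),\qquad iw_1+w_2'=0,\qquad w_{|y=0}=0
\]
on $\{y>0\}$. We need the bound $C_\epsilon e^{\epsilon t}$ for its solutions, uniformly in $\eta>0$.

Since
\[
\tfrac12\tfrac d{dt}\n w^2+\eta\n w_{H^1}^2\leq\tfrac12\n w^2,
\]
we may assume $\eta\leq1/2$. Let $\mathcal A$ be the generator. By the Gearhart--Pr\"uss theorem, it suffices to show that $\n w\leq C\n f$ when $w\in D(\mathcal A)$, $\re z\geq\epsilon$ and $f=(z-\mathcal A)w$. Indeed, by connectedness this estimate places the half-plane in the resolvent set. In what follows, constants depend only on $\epsilon$.

As $f_2(0)=0$, the extension of $f$ by zero to $\R$ is divergence-free. On the whole line, the Fourier formula above and \eqref{eq:det} bound the semigroup by $1+t$. Its Laplace transform gives a solution $\tilde w$ of the resolvent equation on $\R$. Together with the energy inequality, this yields $\n{\tilde w}+\sqrt\eta\n{\tilde w'}\leq C\n f$. Since $\tilde w_2'=-i\tilde w_1$, we get
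\[
|\tilde w_2(0)|\leq C\n f,\qquad|\tilde w_1(0)|\leq C\eta^{-1/4}\n f .
\]
On $\{y>0\}$, write $w-\tilde w=(\psi',-i\psi)$ with $\psi\in H^2$. Then $\omega=\psi''-\psi$ is an $L^2$ solution of $\eta\omega''=(z+\eta+iy)\omega$. It is therefore a multiple of $q'$, where
\[
q(y)=\frac{A_0(\zeta(y))}{A_0(\zeta(0))},\qquad\zeta(y)=\eta^{-1/3}\big(y-i(z+\eta)\big).
\]
We have $\im\zeta(y)\leq-\epsilon\eta^{-1/3}$. So \eqref{eq:airy} gives $|q(y)|\leq e^{-\ell y}$ with $\ell=c(\epsilon/\eta)^{1/2}$.

Let $\psi_*\in H^2$ solve $\psi_*''-\psi_*=q'$ with $\psi_*(0)=0$. Testing this equation against $\psi_*$ and against $e^{-y}$, we obtain
\[
\n{\psi_*}_{H^1}\leq\n q\leq C\eta^{1/4},\qquad
|\psi_*'(0)|=\Big|1-\int_0^\infty qe^{-y}dy\Big|\geq\frac\ell{1+\ell}\geq C^{-1}.
\]
Now $\psi=c_1e^{-y}+c_2\psi_*$, with $c_1=\psi(0)$ and $c_2\psi_*'(0)=\psi'(0)+c_1$. Since $w(0)=0$, this gives $|c_1|\leq C\n f$ and $|c_2|\leq C\eta^{-1/4}\n f$. Thus $\n\psi_{H^1}\leq C\n f$, as required.
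\end{proof}

\section{A uniform Fredholm estimate}\label{s:estimate}

From now on we assume Hypothesis \ref{hyp:wall}. All three theorems rest on the following proposition. Its assumption involves only the inviscid amplitude equation.

\begin{proposition}\label{prop:fredholm}
Let $b\in C_c^\infty(\Omega)$ be non-negative and let $\gamma>0$. Assume that, for some $T>0$,
\begin{equation}\label{eq:assumption}
\sup_{x\in\overline\Omega,\ \xi\neq0}\n{B_T(x,\xi)}\,e^{-\int_0^Tb(\Phi_tx)\,dt}<e^{\gamma T}.
\end{equation}
Then there are $C,\nu_0>0$ and a finite rank operator $Q$ on $H$ such that
\[
\n v\leq C\n{(z-L_\nu^b)v}+\n{Qv}
\]
for all $\nu\in(0,\nu_0]$, $\re z\geq\gamma$ and $v\in D(L_\nu)$.
\end{proposition}

We first show that the transport, viscous and pressure terms in the resolvent equation are separately bounded in $L^2$, up to the boundary.

\begin{lemma}\label{lem:regularity}
Let $0\leq\re z\leq\Lambda+1$, $v\in D(L_\nu)$ and $f=(z-L_\nu^b)v$. Let $p$ be the function of mean zero such that
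\begin{equation}\label{eq:strong}
(z+\cL+2A+b-\nu\Delta)v+\nabla p=f .
\end{equation}
Then, with $C$ independent of $z$ and $\nu$,
\[
\sqrt\nu\n v_{H^1}+\n{(z+\cL)v}+\nu\n v_{H^2}+\n{\nabla p}\leq C(\n v+\n f).
\]
\end{lemma}

\begin{proof}
The first term is bounded by \eqref{eq:energy}. Since $v\in H^2\cap V$, the curve $t\mapsto\Phi_t^*v$ lies in $V$ and is differentiable in $H^1$. Hence $g=(i\im z+\cL)v$ belongs to $V$. Testing \eqref{eq:strong} against $g$ gives
\[
\n g^2+\nu\re\langle\nabla v,\nabla\cL v\rangle\leq C(\n v+\n f)\n g .
\]
Since $u$ is divergence-free and tangent to $\partial\Omega$, we have $\re\langle\nabla v,u\cdot\nabla(\nabla v)\rangle=0$. So the second term on the left is $\mathcal O(\nu\n v_{H^1}^2)$, and we obtain the bound on $g$. The equation now bounds $\nu P\Delta v$. The Stokes estimate $\n v_{H^2}\leq C(\n{P\Delta v}+\n v)$ (see \cite[Chapter IV]{Ga}) bounds $\nu\n v_{H^2}$, and then \eqref{eq:strong} bounds $\nabla p$.
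\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:fredholm}]
The left-hand side of \eqref{eq:assumption} is submultiplicative in $T$. By \eqref{eq:kelvin} and Lemma \ref{lem:couette}, after replacing $T$ by a large multiple we have
\begin{equation}\label{eq:half}
g_T(x)e^{-\int_0^Tb(\Phi_tx)\,dt}\leq\tfrac12e^{\gamma T}\qquad\text{for all }x\in\overline\Omega .
\end{equation}

Suppose that the proposition fails. Take $C=n$, $\nu_0=1/n$, and for $Q$ take $n$ times the projector on the first $n$ vectors of an orthonormal basis. We get sequences such that
\[
\nu_n\to0,\quad\re z_n\geq\gamma,\quad\n{v_n}=1,\quad v_n\rightharpoonup0,\quad f_n=(z_n-L_{\nu_n}^b)v_n\to0 .
\]
We drop the index $n$, and $o(1)$ refers to $n\to\infty$. By \eqref{eq:energy}, eventually $\re z\leq\Lambda+1$. By Lemma \ref{lem:regularity}, the functions
\[
m=|v|+\nu|\nabla^2v|+|\nabla p|
\]
are bounded in $L^2$. In particular $\nu\Delta v\rightharpoonup0$. Applying $P$ and $1-P$ to \eqref{eq:strong}, we find $(z+\cL)v\rightharpoonup0$ and $\nabla p\rightharpoonup0$. Hence $p\to0$ in $L^2$.

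\emph{Step 1: localization.} Let $\delta>0$ be small. Choose finitely many real smooth functions $\chi_j$, with supports of diameter at most $\delta$, such that $\sum\chi_j^2=1$ on $\overline\Omega$. Below, the constants $C$ do not depend on $\delta$ or $j$, while the terms $o(1)$ may.

Fix $\chi=\chi_j$ and a point $x\in\supp\chi$, taken on $\partial\Omega$ if the support meets $\partial\Omega$. For $t\in[0,T]$, set
\[
\chi_t=\chi\circ\Phi_{-t},\qquad F(t)=e^{zt}\chi_tv,\qquad q(t)=e^{zt}\chi_tp .
\]
Since $(\partial_t+u\cdot\nabla)\chi_t=0$, we have
\begin{equation}\label{eq:local}
(\partial_t+\cL+2A+b-\nu\Delta)F+\nabla q=e^{zt}\big(\chi_tf+p\nabla\chi_t-\nu[\Delta,\chi_t]v\big).
\end{equation}
The right-hand side is $o(1)$ in $L^2$, uniformly in $t$.

\emph{Step 2: freezing the coefficients.} Let $E$, $A(t)$ and $M_t$ be associated with $x$ as in \S\ref{ss:models}. Choose a volume preserving chart $\kappa$ with $\kappa(0)=x$ and $d\kappa(0)=1$. If $x\in\Omega$, we take a translation. If $x\in\partial\Omega$, we write $\partial\Omega$ as a graph over its tangent plane and add the graph function to the normal coordinate, so that $\kappa$ maps $E$ to $\Omega$ near $0$. Put
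\[
\Psi_t=\Phi_t\circ\kappa\circ M_t^{-1},\qquad W(t)=\Psi_t^*F(t),\qquad\pi(t)=q(t)\circ\Psi_t,
\]
and extend $W$ and $\pi$ by zero to $E$. The maps $\Psi_t$ preserve volume and have bounded derivatives. On the support of $\chi_t\circ\Psi_t$ we have $d\Psi_t=1+\mathcal O(\delta)$. Differentiating the identity $M_t^*W=\kappa^*\Phi_t^*F$ gives the exact relation
\[
\big(\partial_t+(A(t)y)\cdot\nabla-A(t)\big)W=\Psi_t^*(\partial_t+\cL)F .
\]
Pulling back the other terms of \eqref{eq:local} changes their leading coefficients by $\mathcal O(\delta)$. It also produces lower order viscous terms, of size $\nu(|\nabla F|+|F|)$, which are $o(1)$ in $L^2$. So $(W,\pi)$ satisfies the first line of \eqref{eq:model} with $r'=0$ and
\[
\n{r(t)}\leq C\delta\n{\chi_tm}+o(1).
\]
Moreover, $W$ vanishes on $\partial E$.

\emph{Step 3: correcting the divergence.} Let $O=E\cap\{|y|<2\delta\}$. The field $M_t^*W=e^{zt}\kappa^*(\chi\Phi_t^*v)$ belongs to $H_0^1(O)$. Its divergence $D(t)$ therefore has mean zero, and
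\[
D(t)=e^{zt}(\nabla\chi\cdot\Phi_t^*v)\circ\kappa,\qquad
\partial_tD(t)=e^{zt}\big(\nabla\chi\cdot\Phi_t^*(z+\cL)v\big)\circ\kappa .
\]
Both functions are bounded in $L^2(O)$ uniformly in $t$ and $n$, and tend weakly to $0$ for each $t$. Let $\mathcal B$ be a bounded right inverse of the divergence, from the functions of mean zero in $L^2(O)$ to $H_0^1(O)$ \cite[Chapter III]{Ga}. It is compact as a map to $L^2(O)$. Hence $\mathcal BD$, $\mathcal B\partial_tD$ and $\sqrt\nu\,\nabla\mathcal BD$ tend to $0$ in $L^2(O)$ for each $t$. By dominated convergence, they also tend to $0$ in $L^2((0,T)\times O)$.

It follows that $w=W-(M_t^{-1})^*\mathcal BD$ solves the full problem \eqref{eq:model}, with $(r,r')$ changed only by $o(1)$. From \eqref{eq:duhamel} and \eqref{eq:half} we get
\[
e^{T\re z}\n{\chi_Tv}\leq\big(\tfrac12+C\delta\big)e^{\gamma T}\n{\chi v}+C\delta\Big(\int_0^T\n{\chi_tm}^2dt\Big)^{1/2}+o(1).
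\]

\emph{Step 4: summation.} For every $t$ we have $\sum_j(\chi_j\circ\Phi_{-t})^2=1$. Taking the $\ell^2$ norm in $j$ of the last inequality gives
\[
e^{\gamma T}\leq\big(\tfrac12+C\delta\big)e^{\gamma T}+C\delta+o(1).
\]
This is impossible when $\delta$ is small.
\end{proof}

\section{Euler eigenvalues as inviscid limits}\label{s:limit}

In \S\ref{ss:stability} we turn a uniform Fredholm estimate into convergence of eigenvalues. We apply this in the energy space in \S\ref{ss:proof1}, and in a space with a weighted vorticity norm in \S\ref{ss:proof2}.

\subsection{Stability of eigenvalues}\label{ss:stability}

\begin{lemma}\label{lem:stability}
Let $\cY$ be a Hilbert space with continuous inclusions $V\subseteq\cY\subseteq H$. Let $K$ be a compact operator from $\cY$ to a Hilbert space. Assume that
\begin{equation}\label{eq:abstract}
\n v_\cY\leq C_0\n{(z-L_\nu^b)v}_\cY+\n{Kv}
\end{equation}
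for small $\nu>0$, $\re z\geq\gamma$ and all $v\in D(L_\nu)$ with $L_\nu^bv\in\cY$. Let $\Sigma$ be the set of eigenvalues in $\{\re z\geq\gamma\}$ of $L_0^b$ acting on $\cY$, and assume that $\Sigma$ has no accumulation point. Then:
\begin{enumerate}[label=(\roman*)]
\item on every closed subset of $\{\re z\geq\gamma\}$ disjoint from $\Sigma$, the resolvent of $L_\nu^b$ exists and is uniformly bounded on $\cY$ for small $\nu$;
\item the spectrum of $L_\nu^b$ converges to $\Sigma$ in $\{\re z>\gamma\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
All norms and weak limits are taken in $\cY$. Suppose that $\nu_n\to0$, $\re z_n\geq\gamma$, $\n{v_n}=1$ and $(z_n-L^b_{\nu_n})v_n\to0$. Along a subsequence, $v_n\rightharpoonup v$, and $v\neq0$ by \eqref{eq:abstract}. For $\varphi\in\cV$, the numbers $z_n\langle v_n,\varphi\rangle_H$ are bounded, so $z_n$ is bounded along this subsequence. By \eqref{eq:closed}, its limit points belong to $\Sigma$. Since $L_\nu^b$ has compact resolvent, this proves (i). It also shows that, for small $\nu$, the eigenvalues of $L_\nu^b$ in $\{\re z\geq\gamma\}$ stay in a bounded set.

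Let $\re z\geq\gamma$ and $z\notin\Sigma$. Let $\nu_n\to0$, and write $R_n(z)=(z-L^b_{\nu_n})^{-1}$. By (i) and \eqref{eq:closed}, if $f_n\rightharpoonup f$, then $R_n(z)f_n$ converges weakly to the unique solution in $\cY$ of $(z-L_0^b)v=f$. In particular, $z$ is in the resolvent set of $L_0^b$ acting on $\cY$.

Now fix $\lambda\in\Sigma$ with $\re\lambda>\gamma$, and a small circle of radius $\varrho<1/C_0$ around it. The associated Riesz projectors $\Pi_n$ of $L^b_{\nu_n}$ and $\Pi$ of $L_0^b$ satisfy
\begin{equation}\label{eq:weakproj}
f_n\rightharpoonup f\quad\Longrightarrow\quad\Pi_nf_n\rightharpoonup\Pi f .
\end{equation}
We claim that unit vectors $v_n=\Pi_nv_n$ cannot tend weakly to $0$. If they did, then $KR_n(z)v_n$ would tend to $0$, boundedly, at each point $z$ of the circle. Applying \eqref{eq:abstract} to $R_n(z)v_n$ and integrating over the circle would give $1\leq C_0\varrho+o(1)$, which is false.

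The claim implies that the ranks of the $\Pi_n$ are bounded. Otherwise, we could choose $v_n$ orthogonal to more and more vectors of a basis of $\cY$. By \eqref{eq:weakproj}, $\Pi$ then has finite rank, at most the lower limit of the ranks of the $\Pi_n$. If $\Pi_n$ had larger rank than $\Pi$ along a subsequence, there would be unit vectors $v_n=\Pi_nv_n$ with $\Pi v_n=0$. By \eqref{eq:weakproj}, each of their weak limits would satisfy $v=\Pi v=0$, against the claim.

So, for small $\nu$, the number of eigenvalues of $L_\nu^b$ inside the circle is the multiplicity of $\lambda$. In particular, $\Sigma\cap\{\re z>\gamma\}$ is bounded, hence finite. Together with (i), this proves (ii).
\end{proof}

\subsection{The energy space}\label{ss:proof1}

\begin{proposition}\label{prop:convergence}
Under the assumptions of Proposition \ref{prop:fredholm}, the spectrum of $L_0^b$ in $\{\re z>\gamma\}$ consists of isolated eigenvalues of finite multiplicity, and the spectrum of $L_\nu^b$ converges to it there.

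Suppose that $\gamma'>\gamma$ is not the real part of one of these eigenvalues, and let $\Pi_\nu$ be the spectral projector of $L_\nu^b$ for $\{\re z>\gamma'\}$. For small $\nu$, the rank and the norm of $\Pi_\nu$ are uniformly bounded, and
\[
\n{e^{tL_\nu^b}(1-\Pi_\nu)}\leq Ce^{\gamma't}\qquad\text{for all }t\geq0 .
\]
\end{proposition}

\begin{proof}
Let $\nu\to0$ in Proposition \ref{prop:fredholm}, with $v$ in the core $\cV$. We find that the same estimate holds for $L_0^b$. Thus $z-L_0^b$ has closed range and finite dimensional kernel for $\re z\geq\gamma$. It is invertible for $\re z>\Lambda$, so it is Fredholm of index $0$ throughout. By the analytic Fredholm theorem, the spectrum of $L_0^b$ in this closed half-plane consists of eigenvalues of finite multiplicity, with no accumulation point.

Lemma \ref{lem:stability} with $\cY=H$ now gives the convergence and the bounds on $\Pi_\nu$. The function $(z-L_\nu^b)^{-1}(1-\Pi_\nu)$ is holomorphic on $\{\re z\geq\gamma'\}$. It is uniformly bounded outside small discs around the eigenvalues of $L_0^b$, and hence inside them by the maximum principle. The Gearhart--Pr\"uss theorem on $\ker\Pi_\nu$ gives the last estimate.
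\end{proof}

\begin{proof}[Proof of Theorem \ref{th:limit}]
With $b=0$, condition \eqref{eq:assumption} holds for every $\gamma>\mu$. So (i) follows from Proposition \ref{prop:convergence}.

Let $\omega$ be the largest among $\mu$ and the real parts of the eigenvalues in (i). For $\gamma'>\omega$ and small $\nu$ we have $\Pi_\nu=0$, so $\n{e^{tL_\nu}}\leq Ce^{\gamma't}$. Since $L_\nu\to L_0$ on the core $\cV$, the Trotter--Kato theorem extends this bound to $\nu=0$. Hence $\omega_0\leq\omega$. Conversely, $\omega_0$ is at least the real part of any eigenvalue. Finally, $\omega_0\geq\mu$ by the geometric optics bound $\n{e^{tL_0}}\geq\sup_{x,\xi}\n{B_t(x,\xi)}$, which is obtained from wave packets supported in $\Omega$ \cite{FV,LH}.
\end{proof}

\subsection{Plane flows}\label{ss:proof2}

The vorticity of an eigenfunction is large in the boundary layer. We measure it with a weight that vanishes on the wall.

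\begin{proof}[Proof of Theorem \ref{th:plane}]
Fix $\gamma>0$, and let $\ell$ be the distance to $\partial\Omega$. By \eqref{eq:couette}, the function $u\cdot\nabla\ell$ and its normal derivative vanish on $\partial\Omega$. So $u\cdot\nabla\ell=\mathcal O(\ell^2)$. Let $g$ be a smooth non-decreasing function, equal to the identity on $[0,1]$ and constant on $[2,\infty)$. For small $\delta>0$, the weight $\rho=g(\ell/\delta)$ satisfies
\begin{equation}\label{eq:weight}
|u\cdot\nabla\rho|\leq\tfrac\gamma2\rho .
\end{equation}
(If $\partial\Omega$ is empty, take $\rho=1$.) Let $\cY$ be the space of $v\in H$ for which $\n v_\cY^2=\n v^2+\n{\rho\curl v}^2$ is finite.

We check \eqref{eq:abstract} for $L_\nu$. Let $\re z\geq\gamma$ and $(z-L_\nu)v=f\in\cY$. The vorticity $\omega=\curl v$ belongs to $H^1$ and solves
\[
(z+u\cdot\nabla-\nu\Delta)\omega=\curl f-v\cdot\nabla\curl u .
\]
Testing against $\rho^2\omega\in H_0^1$ and using \eqref{eq:weight}, we get
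\[
\tfrac\gamma2\n{\rho\omega}^2+\nu\n{\nabla(\rho\omega)}^2\leq\nu\n{\omega\nabla\rho}^2+C(\n f_\cY+\n v)\n{\rho\omega}.
\]
By \eqref{eq:energy}, $\nu\n\omega^2\leq C(\n v^2+\n f^2)$. Therefore $\n v_\cY\leq C(\n f_\cY+\n v)$.

It remains to bound $\n v$. On $\partial\Omega$, \eqref{eq:det} and \eqref{eq:couette} give $\n{B_T}\leq1+\Lambda T$. So for some $T$ we have $\n{B_T}\leq\frac12e^{\gamma T}$ on a neighbourhood $\mathcal N$ of $\partial\Omega$. Choose a non-negative $b\in C_c^\infty(\Omega)$ equal to $\Lambda$ on $\Phi_t(\Omega\setminus\mathcal N)$ for all $t\in[0,T]$. Then \eqref{eq:assumption} holds, and Proposition \ref{prop:fredholm} gives
\[
\n v\leq C\n f+C\n{bv}+\n{Qv}.
\]
The norm of $\cY$ controls the $H^1$ norm on $\supp b$, so $b:\cY\to L^2$ is compact. This proves \eqref{eq:abstract}.

Next we identify the eigenvalues of $L_0$ on $\cY$. Suppose that $v\in\cY$, $\re z\geq\gamma$ and $(z-L_0)v\in H^1$. Then $\omega=\curl v$ satisfies $(z+u\cdot\nabla)\omega=k$ with $k\in L^2$. By \eqref{eq:weight}, $\rho e^{-zt}\omega\circ\Phi_{-t}\to0$ in $L^2$ as $t\to+\infty$. Hence
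\[
\omega=\int_0^\infty e^{-zt}k\circ\Phi_{-t}\,dt\in L^2,
\]
and so $v\in H^1$. By induction along Jordan chains, the generalized eigenspaces of $L_0$ in $\cY$ and in $H\cap H^1$ coincide for $\re z\geq\gamma$.

Finally, an element of $H\cap H^1$ is determined by its vorticity in $L^2$ and its projection on the finite dimensional space of curl-free fields in $H$. In these variables, $L_0$ is a compact perturbation of the skew-adjoint operator $(-u\cdot\nabla)\oplus0$. Its eigenvalues therefore have no accumulation point in $\{\re z>0\}$. Lemma \ref{lem:stability} applies, and $\gamma>0$ was arbitrary.
\end{proof}

\section{Eigenvalues generated by invariant tori}\label{s:tori}

In this section we assume Hypothesis \ref{hyp:tori} and prove Theorem \ref{th:tori}. The trace formula is stated in \S\ref{ss:trace}. It is proved in \S\ref{ss:traceproof}, with the help of a parametrix built in \S\ref{ss:parametrix}. In \S\ref{ss:periodic} we find a rational torus whose contribution is large.

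\subsection{A trace formula}\label{ss:trace}

It is enough to prove Theorem \ref{th:tori} for $\gamma$ close to $\mu$. So we fix
\[
\mu(\overline\Omega\setminus\cW)<\gamma_0<\gamma<\mu,\qquad K=\frac4{\mu-\gamma}.
\]
By compactness, there are $T>0$ and an open interval $J_0\Subset J$ such that
\begin{equation}\label{eq:outside}
\sup\big\{\n{B_T(x,\xi)}:x\in\overline\Omega\setminus(J_0\times\T^2),\ \xi\neq0\big\}<e^{\gamma_0T}.
\end{equation}
Let $\epsilon\in(0,\mu-\gamma)$ be such that $\mu+\epsilon$ is not the real part of an eigenvalue of $L_0$. Let $\Pi_\nu$ be the spectral projector of $L_\nu$ for $\{\re z>\mu+\epsilon\}$, and put
\[
G(t)=e^{tL_\nu}(1-\Pi_\nu).
\]
By Proposition \ref{prop:convergence}, $\n{\Pi_\nu}_1\leq C$ and $\n{G(t)}\leq Ce^{(\mu+\epsilon)t}$ for small $\nu$. In this section, constants may depend on $\epsilon$, but not on $t$ or $\nu$.

On $\cW$, let $Y=\varpi'(I)\cdot\partial_\theta$. This vector field does not vanish. If a wave vector is written as the covector $\xi=\eta\,dI+\zeta\cdot d\theta$, then
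\begin{equation}\label{eq:covector}
\xi_t=(\eta-t\,\zeta\cdot\varpi'(I))\,dI+\zeta\cdot d\theta,\qquad\zeta\cdot\varpi'(I)=\xi\cdot Y .
\end{equation}
Let $I_0$ be a rational torus with least period $T_0$. For $x=(I_0,\theta)$ and $\xi\perp Y(x)$ we have $\xi_{T_0}=\xi$. By \eqref{eq:det},
\[
M(\theta,\xi)=B_{T_0}(x,\xi)
\]
is then a real endomorphism of the plane $\xi^\perp$ with determinant $1$.

\begin{proposition}\label{prop:trace}
Let $I_0\in J_0$ be a rational torus. There is a smooth positive function $j$ on $\T^2$ with the following property. If $\nu$ is small and $t=nT_0$, with $n$ an integer and $K\leq t/\log(1/\nu)\leq2K$, then
\[
\tr G(t)=\frac1t\int_{\T^2}\int_{\xi\perp Y}e^{-\nu\int_0^t|\xi_s|^2ds}\,\tr\big(M(\theta,\xi)^n\big)\,j(\theta)\,d\xi\,d\theta+\mathcal O\big(\nu^{-1/2}e^{(\mu+2\epsilon)t}\big).
\]
\end{proposition}

The trace is well defined by the following crude estimate.

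\begin{lemma}\label{lem:tracenorm}
For every non-negative $b\in C_c^\infty(\Omega)$ we have $\n{e^{L_\nu^b}}_1\leq C\nu^{-4}$.
\end{lemma}

\begin{proof}
Let $v(t)=e^{tL_\nu^b}f$. By \eqref{eq:energy}, $\int_0^1\n v_{H^1}^2dt\leq C\nu^{-1}\n f^2$. Testing the equation against $P\Delta v$ gives $\frac d{dt}\n{\nabla v}^2\leq C\nu^{-1}\n v_{H^1}^2$. Hence $\n{v(1/4)}_{H^1}\leq C\nu^{-1}\n f$. In dimension $3$, the inclusion $H^1\subseteq L^2$ belongs to the Schatten class of exponent $4$. Apply H\"older's inequality to $(e^{L_\nu^b/4})^4$.
\end{proof}

\subsection{A parametrix for long times}\label{ss:parametrix}

Let $\cS^m$ be the space of smooth matrix-valued functions $a(t,x,\xi)$, defined for $t\geq0$ and depending on $\nu$, with the following two properties. They vanish unless $|\xi|\geq1$ and $x$ lies in a fixed compact subset of $\cW$. For all $\alpha,\beta,N$ and all $\epsilon'>0$, they satisfy
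\begin{equation}\label{eq:symbol}
|\partial_x^\alpha\partial_\xi^\beta a|\leq Ce^{(\mu+\epsilon')t}|\xi|^{m-|\beta|}(1+\nu t|\xi|^2)^{-N}.
\end{equation}
Extend functions on $\Omega$ by zero and lift them to $\R^3$. Define $\Op_t(a)$ by
\[
(\Op_t(a)f)(\Phi_tx)=(2\pi)^{-3}\iint e^{i(x-y)\cdot\xi}a(t,x,\xi)f(y)\,dy\,d\xi .
\]
This is a pseudodifferential operator followed by a unitary change of variables. So its operator norm is $\mathcal O(e^{(\mu+\epsilon')t})$ if $m\leq0$, and the same bound holds for its trace norm if $m\leq-4$.

Let $\pi_\xi$ be the orthogonal projector on $\xi^\perp$. Fix a smooth function $\psi(\xi)$ equal to $0$ for $|\xi|\leq1$ and to $1$ for $|\xi|\geq2$. The leading symbol in the next lemma is the one used in \cite{SF}. What we need in addition is a remainder controlled in trace norm for all times.

\begin{lemma}\label{lem:parametrix}
Let $\chi,b\in C_c^\infty(\cW)$ with $b\geq0$. There is $a\in\cS^0$, vanishing for $x\notin\supp\chi$, such that $\Op_t(a)$ maps $C_c^\infty(\Omega)$ to $\cV$ and
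\[
\n{\Op_0(a)-P\chi}_1\leq C,\qquad\n{(\partial_t-L_\nu^b)\Op_t(a)}_1\leq Ce^{(\mu+\epsilon/2)t}.
\]
If $b=0$, then $a-a_0\in\cS^{-1}$, where
\[
a_0=\chi(x)\psi(\xi)\,e^{-\nu\int_0^t|\xi_s|^2ds}\,B_t(x,\xi)\pi_\xi .
\]
\end{lemma}

\begin{proof}
On compact subsets of $\cW$, all derivatives of $\Phi_t$ grow at most polynomially in $t$, and $|\xi_t|/|\xi|$ and its inverse are $\mathcal O(1+t)$. Such factors are absorbed by $e^{\epsilon't}$. For $a\in\cS^m$ and a smooth function $F$, we have
\begin{equation}\label{eq:calculus}
\begin{gathered}
(\partial_t+u\cdot\nabla)\Op_t(a)=\Op_t(\partial_ta),\qquad F\Op_t(a)=\Op_t\big((F\circ\Phi_t)a\big),\\
\partial_k\Op_t(a)-\Op_t\big(i(\xi_t)_ka\big)\in\Op_t(\cS^m).
\end{gathered}
\end{equation}

Let $Z(t,x,\xi)$ be the matrix in \eqref{eq:amplitude}. Its propagator from time $s$ to time $t$ is $\mathcal O(e^{(\mu+\epsilon')(t-s)})$ on $\xi_s^\perp$. Since $\xi_t\cdot a$ is conserved and $\mu>0$, variation of constants gives the same bound on all of $\mathbb C^3$, up to a power of $1+t$. Differentiating the equation gives it also for the derivatives in $x$ and $\xi$, on $|\xi|=1$. Consequently, the propagator $U(t,s)$ of $Z-b\circ\Phi_t-\nu|\xi_t|^2$ satisfies
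\begin{equation}\label{eq:propagator}
|\partial_x^\alpha\partial_\xi^\beta U(t,s)|\leq Ce^{\mu(t-s)+\epsilon't}|\xi|^{-|\beta|}\big(1+\nu(t-s)|\xi|^2\big)^{-N}.
\end{equation}

Write $\mathcal T^m=\cS^m+\nu\cS^{m+2}$. Given $c\in\cS^m$ and $g\in\mathcal T^m$, we solve approximately the problem
\begin{equation}\label{eq:cauchy}
(\partial_t-L_\nu^b)w=P\Op_t(g),\qquad w(0)=P\Op_0(c).
\end{equation}
Let $a$ be the solution of
\[
\partial_ta=(Z-b\circ\Phi_t-\nu|\xi_t|^2)a+\pi_{\xi_t}g,\qquad a_{|t=0}=\pi_\xi c_{|t=0}.
\]
Then $\xi_t^\top a=0$. We have $a\in\cS^m$, by \eqref{eq:propagator} and the elementary bound
\[
\int_0^t\frac{(1+\nu|\xi|^2)\,ds}{(1+\nu(t-s)|\xi|^2)^{N}(1+\nu s|\xi|^2)^{N+2}}\leq\frac{1+t}{(1+\nu t|\xi|^2)^{N}} .
\]
The equation then gives $\partial_ta\in\mathcal T^m$. Taking the cross product column by column, put
\[
w=\curl\Op_t\big(i|\xi_t|^{-2}\,\xi_t\times a\big)=\Op_t(a+a'),
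\]
where $a'\in\cS^{m-1}$ and $\partial_ta'\in\mathcal T^{m-1}$. This operator maps $C_c^\infty(\Omega)$ to $\cV$. By \eqref{eq:calculus},
\[
(\partial_t+u\cdot\nabla+A+b-\nu\Delta)w-\Op_t(g+\xi_tq)\in\Op_t(\mathcal T^{m-1}),
\]
where $q=|\xi_t|^{-2}\xi_t^\top\big(2(A\circ\Phi_t)a-g\big)$ is a row vector in $\mathcal T^{m-1}$. Modulo $\Op_t(\mathcal T^{m-1})$, the operator $\Op_t(\xi_tq)$ equals $-i\nabla\Op_t(q)$, which is annihilated by $P$. For the same reason, $P\Op_0((1-\pi_\xi)c)\in P\Op_0(\cS^{m-1})$. So $w$ solves \eqref{eq:cauchy} up to data of the same form, with $m$ replaced by $m-1$.

Start from $c_{|t=0}=\chi\psi$ and $g=0$, noting that $\chi-\Op_0(\chi\psi)$ is of trace class. After six steps, the remaining data lie in $\cS^{-6}$ and $\mathcal T^{-6}\subseteq\cS^{-4}$. This gives the trace norm bounds. No step enlarges the support in $x$, and for $b=0$ the first step produces $a_0$.
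\end{proof}

\subsection{Proof of the trace formula}\label{ss:traceproof}

Choose a non-negative $b\in C_c^\infty(\cW)$ that depends only on $I$ and equals $\Lambda$ for $I\in J_0$. Choose $\chi\in C_c^\infty(\cW)$, also depending only on $I$, with $\chi=1$ on $\supp b$. We first show that the rest of the domain, including the walls, contributes little to the trace.

\begin{lemma}\label{lem:localization}
Let $a$ be given by Lemma \ref{lem:parametrix} for the cut-off $\chi$ and no absorbing term. For $t\geq K\log(1/\nu)$,
\[
\tr G(t)=\tr\Op_t(a)+\mathcal O(e^{(\mu+2\epsilon)t}).
\]
\end{lemma}

\begin{proof}
Apply $1-\Pi_\nu$ to Duhamel's formula for $\Op_t(a)$, and use the bounds on $G(t)$ and $\Pi_\nu$. Lemma \ref{lem:parametrix} gives
\begin{equation}\label{eq:approx}
\n{G(t)P\chi-\Op_t(a)}_1\leq Ce^{(\mu+\epsilon)t}.
\end{equation}
Since $\tr G(t)=\tr(G(t)P\chi)+\tr((1-\chi)G(t)P)$, it remains to bound $\n{(1-\chi)G(t)}_1$.

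By \eqref{eq:outside}, the function $b$ satisfies \eqref{eq:assumption} with exponent $\gamma_0$. Proposition \ref{prop:convergence} provides spectral projectors $\Pi_\nu^b$ of $L_\nu^b$ such that $\n{\Pi^b_\nu}_1\leq C$ and such that $G^b(t)=e^{tL_\nu^b}(1-\Pi_\nu^b)$ is $\mathcal O(e^{\gamma t})$. Use Lemma \ref{lem:parametrix} with $b$ as both the cut-off and the absorbing term. As in \eqref{eq:approx}, the resulting parametrix approximates $G^b(t)Pb$. Its values are supported in the invariant set $\supp b$, so
\[
\n{(1-\chi)G^b(t)Pb}_1\leq Ce^{(\mu+\epsilon)t}\qquad\text{for all }t\geq0 .
\]
Since $L_\nu=L_\nu^b+Pb$, Duhamel's formula gives
\[
G(t)=\Pi_\nu^bG(t)+G^b(t)(1-\Pi_\nu)+\int_0^tG^b(t-s)Pb\,G(s)\,ds .
\]
Using Lemma \ref{lem:tracenorm} for the second term, we obtain
\[
\n{(1-\chi)G(t)}_1\leq C\nu^{-4}e^{\gamma t}+C(1+t)e^{(\mu+\epsilon)t}.
\]
By the choice of $K$, we have $\nu^{-4}e^{\gamma t}\leq e^{\mu t}$.
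\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:trace}]
Put $h=\sqrt\nu$. For a symbol $c$, let
\[
\check c(x,y)=(2\pi)^{-3}\int e^{iy\cdot\xi}\tr c(t,x,\xi)\,d\xi .
\]
If $c\in\cS^m$ with $m\in\{0,-1\}$ and $t\geq1$, then \eqref{eq:symbol} and a dyadic decomposition in $\xi$ give
\begin{equation}\label{eq:kernel}
|\partial_x^\alpha\partial_y^\beta\check c(x,y)|\leq Ce^{(\mu+\epsilon')t}(h+|y|)^{-3-m-|\beta|}(1+|y|)^{-N}.
\end{equation}
Let $y(x)\in\R^3$ be a shortest representative of $x-\Phi_tx$ modulo $\Gamma$. We integrate the kernel of $\Op_t(a)$ over the diagonal. The other representatives stay away from $0$, so
\[
\tr\Op_t(a)=\int\check a(x,y(x))\,dx+\mathcal O(e^{(\mu+\epsilon)t}).
\]

We claim that, for every $\epsilon'>0$,
\begin{equation}\label{eq:separation}
|y(x)|\geq C^{-1}e^{-\epsilon't}|I-I_0|\qquad\text{on }\supp\chi .
\end{equation}
Indeed, $|y(x)|$ is comparable to the distance $D$ from $t\varpi(I)$ to $\Z^2$, and we may assume that $D$ is small. By Hypothesis \ref{hyp:tori}(a), the polar angle of $\varpi$ has a non-vanishing derivative. So the nearest lattice point has the form $t'\varpi(I')$, with $|I-I'|\leq CD/t$ and $|t-t'|\leq CD$. If $I'=I_0$, then $|I-I_0|\leq CD$. Otherwise $t$ and $t'$ are periods of different tori, and Hypothesis \ref{hyp:tori}(c) gives $D\geq C^{-1}e^{-\epsilon't}$. This proves \eqref{eq:separation}.

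Call a term negligible if it is $\mathcal O(h^{-1}e^{(\mu+\epsilon)t})$, and write $s=I-I_0$. By \eqref{eq:kernel} and \eqref{eq:separation}, the contribution of $a-a_0\in\cS^{-1}$ is negligible. So is the contribution of $a_0$ on $|s|\geq h^{1/2}$. For $|s|\leq h^{1/2}$, Taylor's formula gives
\[
y(x)=-ts\,Y(I_0,\theta)+\mathcal O(t^2s^2),
\]
and $t|s|=o(1)$ because $t=\mathcal O(\log(1/h))$. In this region, replace $y(x)$ by its linear part. Also replace $I$ by $I_0$ in the first argument of $\check a_0$ and in the volume density. By \eqref{eq:kernel}, the error is at most
\[
Ce^{(\mu+\epsilon)t}\int_\R\Big(\frac{s^2}{(h+|s|)^4}+\frac{|s|}{(h+|s|)^3}\Big)ds,
\]
which is negligible. We may then extend the integral to all $s\in\R$, again at a negligible cost. By Fourier inversion,
\[
\int_\R\check a_0(x,-tsY)\,ds=\frac1{(2\pi)^2t|Y|}\int_{\xi\perp Y}\tr a_0(t,x,\xi)\,d\xi .
\]
Here $\chi(x)=1$ and $\tr(B_t\pi_\xi)=\tr M^n$. Removing the cut-off $\psi$ costs $\mathcal O(e^{(\mu+\epsilon)t})$. Lemma \ref{lem:localization} now gives the formula, with $j$ equal to the volume density divided by $(2\pi)^2|Y|$.
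\end{proof}

\subsection{Approximation by rational tori}\label{ss:periodic}

Analyticity is used only in the next lemma, whose proof relies on two results from ergodic theory.
\begin{itemize}
\item For a continuous subadditive cocycle over a continuous flow on a compact metric space, the uniform growth rate is the supremum of the growth rates of the ergodic invariant measures \cite{Sc}.
\item Let $\mathsf C$ range over the bounded holomorphic matrix functions on a fixed strip around $\T$. The Lyapunov exponent
\[
\mathsf L(\alpha,\mathsf C)=\lim_{n\to\infty}\frac1n\int_\T\log\n{\mathsf C(\vartheta+(n-1)\alpha)\cdots\mathsf C(\vartheta)}\,d\vartheta
\]
is jointly continuous in $(\alpha,\mathsf C)$ at every point where $\alpha$ is irrational. This is proved in \cite{AJS}, extending \cite{BJ}.
\end{itemize}

\begin{lemma}\label{lem:periodic}
There are a rational torus $I_0\in J_0$ and a pair $(\theta,\xi)$ with $\xi\perp Y$ such that the spectral radius of $M(\theta,\xi)$ exceeds $e^{(\mu-\epsilon)T_0}$.
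\end{lemma}

\begin{proof}
Apply the first result to $\log\n{B_t}$ over the flow $(\Phi_tx,\xi_t/|\xi_t|)$ on $\overline\Omega\times\mathbb S^2$. We get an ergodic measure with growth rate larger than $\mu-\epsilon$. By \eqref{eq:outside} and ergodicity, it lives over a single torus $I_*\in J_0$. By \eqref{eq:covector}, directions with $\xi\cdot Y\neq0$ are not recurrent, while the other directions have constant coordinates $(\eta,\zeta)$. So the measure is carried by the direction of one invariant field of covectors on this torus,
\[
\xi^I=\eta\,dI+c\,\varpi'(I)^\perp\cdot d\theta\quad\text{at }I=I_*,
\]
where $(\eta,c)\neq(0,0)$ are constants. If $I_*$ is rational, the measure is carried by a periodic orbit, and we are done.

Otherwise, the measure projects to the Lebesgue measure on $\T^2$. For $I$ near $I_*$, the flow returns to the circle $\{\theta_2=0\}$ after the time $1/|\varpi_2(I)|$, and rotates it by $\alpha(I)=\varpi_1(I)/|\varpi_2(I)|$. The plane $(\xi^I)^\perp$ has a basis whose coefficients in $(\partial_I,\partial_\theta)$ are independent of $\theta$ and continuous in $I$. In this basis, $B_t$ at the return time is a matrix $\mathsf C_I(\theta_1)$. It is holomorphic on a fixed strip and continuous in $I$.

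The second result gives $|\varpi_2(I)|\,\mathsf L(\alpha(I),\mathsf C_I)>\mu-\epsilon$ for $I$ near $I_*$. Since $\alpha'\neq0$, we can take such an $I=I_0\in J_0$ that is rational. The left-hand side is then the average of $T_0^{-1}$ times the logarithm of the spectral radius of $M(\theta,\xi^{I_0})$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tori}]
Let $I_0$ be given by Lemma \ref{lem:periodic}. For small $\nu$, choose an \emph{even} $n$ such that $t=nT_0$ lies in the range of Proposition \ref{prop:trace}. Since $M$ is real with determinant $1$, we have everywhere
\[
\tr M^n=(\tr M^{n/2})^2-2\geq-2 .
\]
On a non-empty open conic set of pairs $(\theta,\xi)$, independent of $n$, the eigenvalues of $M$ are real and $\tr M^n\geq e^{(\mu-\epsilon)t}$. Moreover, for $\xi\perp Y$ the vector $\xi_s$ is periodic, so $\int_0^t|\xi_s|^2ds$ is comparable to $t|\xi|^2$. As $\mu-\epsilon>0$, Proposition \ref{prop:trace} gives, for small $\nu$,
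\[
|\tr G(t)|\geq C^{-1}\nu^{-1}t^{-2}e^{(\mu-\epsilon)t}-C\nu^{-1/2}e^{(\mu+2\epsilon)t}.
\]

Let $N_\nu$ be the number of eigenvalues of $L_\nu$ in $\{\re z>\gamma\}$. By Lidskii's theorem, $\tr G(t)$ is the sum of $e^{t\lambda}$ over the eigenvalues $\lambda$ of $L_\nu$ with $\re\lambda\leq\mu+\epsilon$. Weyl's inequality and Lemma \ref{lem:tracenorm} give $\sum_\lambda e^{\re\lambda}\leq C\nu^{-4}$. Hence
\[
|\tr G(t)|\leq N_\nu e^{(\mu+\epsilon)t}+C\nu^{-4}e^{\gamma t}\leq(N_\nu+C)e^{(\mu+\epsilon)t}.
\]
Comparing the two bounds and using $t\leq2K\log(1/\nu)$, we find
\[
N_\nu+C\nu^{-1/2}\geq C^{-1}t^{-2}\nu^{-1+6K\epsilon}.
\]
Since $K$ does not depend on $\epsilon$, and $\epsilon$ can be taken arbitrarily small, $N_\nu\geq\nu^{-1+\delta}$ for small $\nu$.

In particular, $\liminf s(L_\nu)\geq\mu$. By Theorem \ref{th:limit}, $\limsup s(L_\nu)\leq\omega_0$, and $s(L_\nu)\to\omega_0$ if $\omega_0>\mu$. Thus $s(L_\nu)\to\omega_0$ in all cases.
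\end{proof}

\section{Examples}\label{s:examples}

We apply Theorem \ref{th:limit} to profiles that depend on two variables in \S\ref{ss:streaks}. In \S\ref{ss:shells} we exhibit flows that satisfy Hypothesis \ref{hyp:tori}.

\subsection{Streaks and ducts}\label{ss:streaks}

Let $\Omega=(\R/L\Z)\times D$ and $u=U(x_2,x_3)e_1$, where $U$ is smooth on $\overline D$ and locally constant on $\partial D$. Hypothesis \ref{hyp:wall} holds. Along each streamline $A$ is constant, and $Ay=\alpha y_2e_1$ in suitable orthonormal coordinates. In these coordinates, \eqref{eq:amplitude} conserves $|\xi_t|^2a_2$ and gives $|\dot a|\leq|\alpha a_2|$. Since $|\xi|\leq(1+|\alpha|t)|\xi_t|$, we obtain
\begin{equation}\label{eq:shear}
\n{B_t}\leq C(1+t)^3 .
\end{equation}
Thus $\mu=0$, and the whole unstable spectrum converges. Profiles of this kind arise in the secondary instability of G\"ortler vortices, one of the problems raised in \cite[\S1.2]{JW}. For a bounded cross-section, Theorem \ref{th:limit} settles the inviscid limit of their unstable modes.

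\subsection{Flows with invariant tori}\label{ss:shells}

The bound \eqref{eq:shear} applies at every point of $\partial\Omega$, so $\mu(\partial\Omega)=0$. When $\cW=\Omega$, Hypothesis \ref{hyp:tori}(b) therefore reduces to $\mu>0$. Condition (c) is generic in the following sense.

\begin{lemma}\label{lem:generic}
If $\varpi$ satisfies Hypothesis \ref{hyp:tori}(a), then $e^{\sigma I}\varpi(I)$ satisfies (a) and (c) for almost every $\sigma\in\R$.
\end{lemma}

\begin{proof}
Condition (a) is preserved, and a period $t$ of the torus $I$ becomes $e^{-\sigma I}t$. Fix a compact $J'\subset J$. For an integer $R\geq1$, there are $\mathcal O(R^2)$ pairs $(t,I)$ such that $I\in J'$ and $t\leq R$ is a period of $I$. Two different tori among them satisfy $|I-I'|\geq C^{-1}R^{-2}$, since distinct directions of lattice vectors of length $\mathcal O(R)$ are that far apart. Hence the set of $\sigma$ such that
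\[
|\log t-\log t'-\sigma(I-I')|\leq R^{-8}
\]
for two such pairs with $I\neq I'$ has measure $\mathcal O(R^{-2})$. By the Borel--Cantelli lemma, for almost every $\sigma$ the new periods are separated by a negative power of their size. This implies (c).
\end{proof}

For a concrete example, use cylindrical coordinates $(r,\phi,x_3)$, with $x_3$ periodic, and let $\Omega=\{1<r<2\}$. Set
\[
u=f(r)\,\partial_\phi+g(r)\,\partial_{x_3},\qquad f=(r-1)(2-r)e^{\sigma r},\qquad g=rf .
\]
This flow vanishes on the walls, and $fg'-f'g=f^2$ does not vanish in $\Omega$. So (a) holds with $I=r$, and (c) holds for almost every $\sigma$ by Lemma \ref{lem:generic}.

To check (b), put $S^2=(rf')^2+(g')^2$ and $e=S^{-1}(rf'e_\phi+g'e_3)$. Take $\xi$ orthogonal to $e_r$ and $e$. For $a=a_1e_r+a_2e$, equation \eqref{eq:amplitude} becomes
\[
\dot a_1=\frac{2rff'}S\,a_2,\qquad\dot a_2=-\frac{S^2+2rff'}S\,a_1 .
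\]
It has an exponentially growing solution when $ff'(S^2+2rff')<0$, which is the criterion of \cite{LS}. This holds near the outer wall. Thus $\mu>0$, and Theorem \ref{th:tori} applies.

The symmetry of this example plays no role. Let $\Psi$ be an analytic volume preserving diffeomorphism of $X$. The push-forward of $u$ by $\Psi$ vanishes on the boundary of $\Psi(\Omega)$, and it satisfies (a) and (c) with the same $\varpi$. On a rational torus near the outer wall, $u$ has a monodromy $M(\theta,\xi)$ with spectral radius larger than $1$. This property persists when $\Psi$ is $C^2$ close to the identity on $\overline\Omega$. Theorem \ref{th:tori} therefore applies to all these deformed flows.

\end{document}
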